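\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hscale=0.72,vscale=0.78,centering]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}\newcommand{\ok}{\overline{k}}\newcommand{\eps}{\varepsilon}
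\DeclareMathOperator{\Fut}{Fut}\DeclareMathOperator{\Mab}{M}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\mult}{mult}

\title[Equivariant K-stability in arbitrary characteristic]{Equivariant K-stability of polarized pairs\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a smooth algebraic group $G$ act on a normal polarized pair over a perfect field of any characteristic. We prove that $G$-equivariant K-semistability implies geometric K-semistability, and that $G$-equivariant K-polystability, imposed also on limits of test configurations, implies geometric K-polystability.
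\end{abstract}
\maketitle

\section{Introduction}

The K-stability of Tian \cite{Tia97} and Donaldson \cite{Don02} is a condition on all test configurations of a polarized variety. When a group $G$ acts, one would like to check only the $G$-equivariant ones, as Kempf's theorem \cite{Kem78} allows in geometric invariant theory. For Fano manifolds and reductive $G$ this was achieved by Datar and Sz\'ekelyhidi \cite{DS16}. For complex log Fano pairs it was achieved for tori in \cite{LX20,LWX21}, and for finite groups by Liu and Zhu \cite{LZ22}. Zhuang \cite{Zhu21} then treated log Fano pairs over all fields of characteristic zero, with $G$ arbitrary for K-semistability and reductive for K-polystability.

For general polarizations the problem was posed by Codogni and Stoppa \cite{CS16}. Tian and Zhang \cite[Theorem 5.1]{TZ26} recently solved its semistable form for complex manifolds and connected reductive $G$, using geodesic rays and Trusiani's entropy approximation \cite{Tru26}. For complex manifolds, Boucksom and Jonsson \cite{BJ25b} showed that equivariant $\widehat{\mathrm K}$-polystability gives a cscK metric, and hence K-polystability by \cite{BDL20}. They ask whether their equivariance statements have algebraic proofs.

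We prove an equivariance theorem for all polarizations, all normal singularities and all characteristics. Throughout, $k$ is a perfect field of characteristic $p\geq0$. A \emph{polarized pair} $(X,\Delta;L)$ consists of a normal, geometrically integral projective $k$-variety $X$ of dimension $n\geq1$, an effective $\bQ$-divisor $\Delta$, and an ample line bundle $L$. We do not require $K_X+\Delta$ to be $\bQ$-Cartier.

\begin{theorem}\label{thm:main}
Let $G$ be a smooth algebraic group acting on a polarized pair $(X,\Delta;L)$.
\begin{enumerate}
\item If $(X,\Delta;L)$ is $G$-equivariantly K-semistable, then $(X,\Delta;L)_{\ok}$ is K-semistable.
\item If $(X,\Delta;L)$ is $G$-equivariantly K-polystable in the limit (Definition \ref{def:limit}), then $(X,\Delta;L)_{\ok}$ is K-polystable.
\end{enumerate}
\end{theorem}

The group may be non-reductive, or finite of order divisible by $p$. Part (1) is false if $k$ is allowed to be imperfect, or $\Delta$ to be non-effective (Example \ref{ex:sharp}).

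The hypothesis in (2) says that limits of equivariant test configurations with Mabuchi invariant tending to zero are products. It follows from $G$-uniform K-stability as in \cite{Li22}, and from equivariant $\widehat{\mathrm K}$-polystability as in \cite{BJ25b}. It asks more than the plain equivariant K-polystability which suffices for log Fano pairs in \cite{LZ22,Zhu21}, and we do not claim (2) under that weaker hypothesis.

Equivariant test configurations also detect the size of the instability. Let $\|\cX\|_\nu$ denote the $L^\nu$-norm of a test configuration.

\begin{theorem}\label{thm:quant}
In the setting of Theorem \ref{thm:main}, let $c\geq0$ and $1\leq\nu<\infty$. If $\Fut(\cX)\geq-c\|\cX\|_\nu$ holds for all $G$-equivariant test configurations over $k$, then it holds for all test configurations over $\ok$.
\end{theorem}

We give two applications. The first is a version for arbitrary polarized pairs of the Galois case of \cite[Theorem 1.2(1)]{LZ22}, and allows wild ramification.

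\begin{theorem}\label{thm:cover}
Let $k=\ok$, and let $\pi:(X,\Delta;L)\to(Y,B;L_Y)$ be a finite Galois morphism of polarized pairs with $K_X+\Delta=\pi^*(K_Y+B)$ and $L=\pi^*L_Y$. If $(Y,B;L_Y)$ is K-semistable, then so is $(X,\Delta;L)$. The converse holds if $\deg\pi$ is invertible in $k$.
\end{theorem}

\begin{corollary}\label{cor:hom}
Let $k=\ok$. If a smooth connected group acts on $(X,L)$ and is transitive on $X$, then $(X,L)$ is K-polystable. The stabilizers may be non-reduced.
\end{corollary}

Section \ref{sec:prelim} sets up norms, valuations and differential operators. In Section \ref{sec:sym} we symmetrize a test configuration. We first average its norm on $\bigoplus_{a,b}H^0(a(K_X+\Delta)+bL)$ by Kempf's method. The average need not be finitely generated, but it remains compatible with Wronskians, and this controls log discrepancies. We then replace it by finitely many valuations, and finally by a test configuration. The last step is closest to the special Fujita approximations proposed by Li \cite{Li21}, which were constructed in characteristic zero by Trusiani and Boucksom \cite{Tru26} and used for klt varieties in \cite{FHX26}. Our argument for it needs neither resolution of singularities nor multiplier ideals. Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:quant}; the polystable part uses the Cartier operator, after reduction modulo primes if $p=0$. Section \ref{sec:appl} contains the applications and examples.

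\section{Preliminaries}\label{sec:prelim}

Our statements are unchanged when $L$ is replaced by a multiple. So we assume that $L$ is very ample and that $A:=\bigoplus_{m\geq0}H^0(X,mL)$ is generated in degree one. We replace $G$ by its image in $\GL(H^0(X,L))$, and put $K=k(X)$.

\subsection{Test configurations and K-stability}
We follow \cite{BHJ17}. A \emph{test configuration} $(\cX,\cL)$ is a normal variety, flat and projective over $\bA^1=\Spec k[t]$, with a relatively ample $\bQ$-line bundle, a $\bG_m$-action lifting the standard one, and an equivariant identification with $(X,L)\times\bG_m$ over $\bG_m$. It is \emph{$G$-equivariant} if the action of $G$ extends to it. We always compactify it trivially over $\infty\in\bP^1$. Let $\Delta_\cX$ be the closure of $\Delta\times\bG_m$, and set
\[
\cK_\cX=K_{\cX/\bP^1}+\Delta_\cX+\cX_{0,\mathrm{red}}-\cX_0,\qquad \bar S=-n(K_X+\Delta)\cdot L^{n-1}/L^n .
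\]
The Mabuchi invariant and the generalized Futaki invariant are
\[
\Mab(\cX)=\frac1{L^n}\Big(\cL^n\cdot\cK_\cX+\frac{\bar S}{n+1}\cL^{n+1}\Big),\qquad
\Fut(\cX)=\Mab(\cX)+\frac{\cL^n\cdot(\cX_0-\cX_{0,\mathrm{red}})}{L^n}.
\]
Neither changes when $\cL$ is twisted by a multiple of $\cX_0$.

The pair is \emph{($G$-equivariantly) K-semistable} if $\Fut\geq0$ on all ($G$-equivariant) test configurations. It is \emph{K-polystable} if it is K-semistable and $\Fut$ vanishes only on product test configurations. These are the ones induced, up to a twist, by one-parameter subgroups of automorphisms of $(X,\Delta;L)$.

\subsection{Norms and valuations}
We use additive norms, as in \cite{BJ25a}. A \emph{norm} on a finite-dimensional vector space $V$ is a $k^*$-invariant function $\chi:V\to\bR\cup\{\infty\}$, infinite only at $0$, with $\chi(s+s')\geq\min\{\chi(s),\chi(s')\}$. A basis $(s_i)$ is \emph{orthogonal} if $\chi(\sum a_is_i)=\min_{a_i\neq0}\chi(s_i)$, and the numbers $\chi(s_i)$ are then the \emph{weights}. Any two norms have a common orthogonal basis.

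For $N=(a,b)\in\bZ^2$ let $\bK_N$ be the space of rational sections of $\omega_X^{a}\otimes L^{b}$, and put
\[
R_N=\{s\in\bK_N:\dv(s)+a\Delta\geq0\},\qquad R_m=R_{0,m}.
\]
Then $\bigoplus R_N$ is a domain containing $A$, and each nonzero homogeneous element divides a nonzero element of $A$. A family of norms on the $R_N$ is \emph{multiplicative} if $\chi(ss')\geq\chi(s)+\chi(s')$. A \emph{norm on $A$} is a multiplicative family with $|\chi|\leq Cm$ on $R_m\setminus\{0\}$. It is \emph{positive} if $\chi\geq m$ on $R_m$.

For norms $\chi,\chi'$ on $A$, take common orthogonal bases $(s_i)$ of $R_m$, and let $d_1(\chi,\chi')$ be the upper limit of the mean of $|\chi(s_i)-\chi'(s_i)|/m$. This is a pseudo-metric \cite{BJ25a}. Likewise $\|\chi\|_\nu^\nu$ is the upper limit of the mean of $|(\chi(s_i)-\bar\chi_m)/m|^\nu$, where $\bar\chi_m$ is the mean weight on $R_m$.

A \emph{graded valuation} is a function $v$ on the nonzero elements of the $\bK_N$ which is additive on products, ultrametric on each $\bK_N$, and zero on $k^*$. \emph{Coordinates} $x=(x_1,\dots,x_n)$ are a separating transcendence basis of $K/k$. We write $\dlog x=\bigwedge_i dx_i/x_i\in\bK_{1,0}$ and $\theta_i=x_i\partial/\partial x_i$. We call $v$ \emph{admissible} if $v(\dlog x)\geq0$ for all $x$. This is a bound on the K\"ahler seminorm of \cite{Tem16}.

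Put $\eps_v(x)=v(\dlog x)-\inf_yv(\dlog y)$. Replacing $x_i$ by $f$ multiplies $\dlog x$ by $\theta_if/f$. Hence
\begin{equation}\label{eq:theta}
v(\theta_if)\geq v(f)-\eps_v(x)\qquad(f\in K).
\end{equation}

Let $\cX$ be a test configuration with $\cX_0=\sum b_EE$. Each $E$ defines a graded valuation $w_E$. On $K$ and on $\bK_{0,1}$ it is $\ord_E/b_E$, where a section of $L$ is viewed as an invariant rational section of $\cL$. On $n$-forms it is $w_E(\omega)=(1+\ord_E(\omega\wedge dt/t))/b_E$. For $0\neq s\in\bK_{a,b}$ we get
\begin{equation}\label{eq:div}
a\cK_\cX+b\cL\sim_\bQ\overline{(\dv(s)+a\Delta)\times\bG_m}+\sum_Eb_Ew_E(s)E.
\end{equation}
We put $\chi_\cX=\min_Ew_E$ and $\|\cX\|_\nu=\|\chi_\cX\|_\nu$. The restriction of $\chi_\cX$ to $A$ determines $(\cX,\cL)$. Let $\mu_\cX$ be the probability measure which gives $w_E$ the mass $b_E(\cL^n\cdot E)/L^n$.

\begin{lemma}\label{lem:comp}
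\begin{enumerate}
\item Each $w_E$ is admissible, and $w_E(\dlog x)=0$ for some $x$.
\item The normalized base change $\cX^{(d)}$ under $t\mapsto t^d$ has norm $d\chi_\cX$ and Mabuchi invariant $d\Mab(\cX)$. For sufficiently divisible $d$, its central fiber is reduced.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The form $\dlog x\wedge dt/t$ has at most a simple pole along $E$, so $w_E$ is admissible. By $\bG_m$-invariance, $\ord_E/b_E$ is the Gauss extension of $v=w_E|_K$ which gives $t$ the value $1$, and $v$ is trivial or divisorial (see \cite[\S4]{BHJ17}). If $v$ is trivial, any $x$ works.

Otherwise $v=(a/b)\ord_F$ with $a,b$ coprime. Let $x_1$ be a uniformizer at $F$, and let $x_2,\dots,x_n$ lift a separating transcendence basis of $k(F)$. If $ia+jb=1$, then $x_1^it^j$ is a uniformizer at $E$, and $x_1^bt^{-a},x_2,\dots,x_n$ restrict to a separating transcendence basis of $k(E)$. This monomial change of variables is unimodular, so $\dlog x\wedge dt/t$ has exactly a simple pole.

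(2) A component over $E$ has valuation $dw_E$ on $K$ and on $\bK_{0,1}$, and hence also on $\bK_{1,0}$ by (1). By \eqref{eq:div}, $\cK_\cX$ pulls back to $\cK_{\cX^{(d)}}$. The multiplicity of the component is the index of $\bZ$ in $\bZ+dv(K^*)$, which is $1$ for divisible $d$.
\end{proof}

Thus (equivariant) K-semistability is equivalent to $\Mab\geq0$ on (equivariant) test configurations.

Let $T$ be a torus acting on $(X,\Delta;L)_{\ok}$ and containing the scalars of $L$. A real cocharacter $\xi$ grades each $R_N\otimes\ok$ by real weights. Let $\chi_\xi(s)$ be the lowest weight occurring in $s$, and call the corresponding component the \emph{initial form} of $s$. Then $\chi_\xi$ is a graded valuation. For integral $\xi$ it is the norm of the product test configuration $\cX_\xi$.

\begin{definition}\label{def:limit}
A $G$-equivariantly K-semistable pair is \emph{$G$-equivariantly K-polystable in the limit} if the following holds. Let $\cY_j$ be $G$-equivariant test configurations and $e_j$ positive integers, such that $\Mab(\cY_j)/e_j\to0$ and $\chi_{\cY_j}/e_j$ is a $d_1$-Cauchy sequence. Then this sequence converges to $\chi_\xi$ for some $T$ and $\xi$.
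\end{definition}

\subsection{Differential operators}
Given coordinates $x$, the substitution $x_i\mapsto x_i(1+\zeta_i)$ extends to the Taylor homomorphism $K\to K[[\zeta]]$, $f\mapsto\sum_\alpha\Theta_\alpha(f)\zeta^\alpha$. If $p=0$, then $\Theta_\alpha=\prod_i\binom{\theta_i}{\alpha_i}$.

If $p>0$ and $q=p^e$, every $s\in\bK_{0,qm}$ has a unique expansion
\[
s=\sum_{J\in\{0,\dots,q-1\}^n}x^Js_J^q,\qquad s_J\in\bK_{0,m}.
\]
For $|\alpha|<q$ the operator $\Theta_\alpha$ is $K^q$-linear and multiplies $x^J$ by $\binom J\alpha$. The iterated Cartier operator $\Tr^e:\bK_{1,qm}\to\bK_{1,m}$ sends $s\dlog x$ to $s_{(0,\dots,0)}\dlog x$. It does not depend on $x$.

\begin{lemma}\label{lem:frob}
If $p>0$, then $v(x^Js_J^q)\geq v(s)-n(q-1)\eps_v(x)$ for every graded valuation $v$.
\end{lemma}
\begin{proof}
Dividing by a $q$-th power, we may assume $s\in K$. For $q=p$, the projection onto $x^JK^p$ is $\prod_i(1-(\theta_i-J_i)^{p-1})$, and we apply \eqref{eq:theta}. The general case follows by induction, since $n(q-1)+qn(p-1)=n(pq-1)$.
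\end{proof}

For $l\geq1$ put $h=\binom{n+l}{n}$ and $h'=\binom{n+l}{n+1}$. The \emph{Wronskian} of $s_1,\dots,s_h\in\bK_N$ is the determinant of their $l$-jets:
\[
\Wr_l(s_1,\dots,s_h)=\det\big(\Theta_\alpha(s_i/u)\big)_{i,\,|\alpha|\leq l}\;u^h(\dlog x)^{h'}\in\bK_{hN+(h',0)}.
\]
It is independent of $x$ and of $0\neq u\in\bK_N$. If all $s_i$ lie in $R_{a,b}$, then $\dv(\Wr_l)+h\lfloor a\Delta\rfloor\geq0$. \emph{Since $\Delta\geq0$}, the Wronskian lies in $R_{hN+(h',0)}$.

For $l=1$ we get $\Jac(s_0,\dots,s_n)=s_0^{n+1}\bigwedge_id(s_i/s_0)$. We have
\begin{equation}\label{eq:jac}
\Jac(gs_0,\dots,gs_n)=g^{n+1}\Jac(s_0,\dots,s_n),\qquad \Wr_l\big((s^\beta)_{|\beta|=l}\big)=\pm\Jac(s_0,\dots,s_n)^{h'}.
\end{equation}
We need the second identity only when $\Jac\neq0$. In that case the $s_i/s_0$ are coordinates, and in them the matrix is triangular.

\begin{lemma}\label{lem:wr}
The norm $\chi=\chi_\cX$ of a test configuration satisfies
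\begin{equation}\label{eq:W}
\chi(\Wr_l(s_1,\dots,s_h))\geq\sum_i\chi(s_i),
\end{equation}
and, if $p>0$,
\begin{equation}\label{eq:C}
\chi(\Tr^es)\geq\chi(s)/q.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to treat each $w_E$. Choose $x$ with $w_E(\dlog x)=0$. By \eqref{eq:theta} and Lemma \ref{lem:frob}, neither the $\Theta_\alpha$ nor the projections $s\mapsto x^Js_J^q$ decrease $w_E$.
\end{proof}

Fix $z_0,\dots,z_n\in R_1$ with $\Jac(z)\neq0$.

\begin{lemma}\label{lem:poly}
There is an integer $C_1$, depending only on the Hilbert function of $A$, such that each nonzero $s\in R_m$ divides in $A$ a nonzero form in $z_0,\dots,z_n$ of degree $C_1m$.
\end{lemma}
\begin{proof}
These forms span a space of dimension at least $(C_1m)^n/n!$. The space $R_{C_1m}/sR_{(C_1-1)m}$ has dimension $O(m(C_1m)^{n-1})$.
\end{proof}

\subsection{Linear systems and volumes}
We use three standard results, valid in every characteristic. For nef $\bQ$-Cartier divisors $D,D'$ on a projective variety of dimension $d$, the inequalities of Siu and of Khovanskii--Teissier are
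\[
\vol(D-D')\geq D^d-d\,D^{d-1}\cdot D',\qquad (D^{d-1}\cdot D')^d\geq(D^d)^{d-1}D'^d ;
\]
see \cite[Theorems 2.2.15 and 1.6.1]{Laz04} and \cite{Cut15}. The third is Fujita approximation \cite[Theorems 2.13 and 3.5]{LM09}. Let $W_\bullet$ be a graded linear series such that $W_m$ defines a birational map for all large $m$. Then $V=\lim d!\dim W_m/m^d$ exists, and the image of this map has degree $(V+o(1))m^d$.

Let $P$ be a finite set of pairs $(s,\lambda)$ with $0\neq s\in R_{a,b}$ and $\lambda\in\bZ_{\geq0}$. Let $\Mov(P)$ be the moving part of the linear system spanned by the elements $s$ and $t^{-\lambda}s$. It is a base point free divisor on a normal model of $X\times\bP^1$, and we intersect such divisors on common models. Let $(\cX,\cL)$ be a test configuration with $\cL$ nef. Pushing $\Mov(P)$ forward to $\cX$ and using \eqref{eq:div} gives
\begin{equation}\label{eq:mov}
\cL^n\cdot\big(a\cK_\cX+b\cL-\Mov(P)\big)\geq L^n\int\min_{(s,\lambda)\in P}(w(s)-\lambda)\,d\mu_\cX(w).
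\end{equation}
The difference is the degree of the horizontal fixed part. So equality holds if $a=0$ and the sections $s$ have no common zero divisor on $X$.

For a positive norm $\chi$ on $A$ put
\[
W_m(\chi)=\bigoplus_{\lambda\in\bZ_{\geq0}}t^{-\lambda}\{s\in R_m:\chi(s)\geq\lambda\},\qquad V(\chi)=\lim_m\frac{(n+1)!\dim W_m(\chi)}{m^{n+1}}.
\]
If $\chi\leq\chi'$, then $d_1(\chi,\chi')=(V(\chi')-V(\chi))/((n+1)L^n)$.

Let $(s_i)$ be an orthogonal basis of $R_m$. Put $\lambda_i=\lfloor\chi(s_i)\rfloor$, $P_m=\{(s_i,\lambda_i)\}$ and $\cA_m=\Mov(P_m)$. Then $\cA_m$ is the moving part of $W_m(\chi)$, so $\cA_m^{n+1}/m^{n+1}\to V(\chi)$. The sections $t^{-\lambda_i}s_i$ embed $X\times\bG_m$ in a projective space over $\bA^1$. The normalization of its closure is a test configuration $(\cY_m,\cL_m)$ with $\cL_m=\cA_m/m$, which we call the \emph{$m$-th approximant} of $\chi$. It depends only on $\chi|_{R_m}$, and it is $G$-equivariant if $\chi$ is $G$-invariant.

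Each component $E$ of its central fiber maps finitely to the projective space. So, after renumbering, the functions $t^{\lambda_0-\lambda_i}s_i/s_0$ for $1\leq i\leq n$ are units at $E$ with algebraically independent residues, and
\begin{equation}\label{eq:mono}
w_E(s_i)=\lambda_i\quad(0\leq i\leq n),\qquad w_E\text{ is monomial on }k[s_0,\dots,s_n].
\end{equation}

For norms on all the $R_N$ and $\eps=a/b$ with $b>0$, let $V_\chi(\eps)$ be the limit of $(n+1)!/(jb)^{n+1}$ times the sum of the weights on $R_{ja,jb}$.

\begin{lemma}\label{lem:vol}
Twist $\cL$ so that it is ample and $\chi_\cX$ is positive. For small rational $\eps$ of either sign, $\chi_\cX\geq b/2$ on $R_{\eps b,b}$, and
\[
V_{\chi_\cX}(\eps)=\cL^{n+1}+(n+1)\eps\,\cL^n\cdot\cK_\cX+O(\eps^2).
\]
\end{lemma}
\begin{proof}
For the first claim, multiply an element of $R_{a,b}$ into $A$ by the $|a|$-th power of a fixed element of $R_{\mp1,b_0}$, and apply each $w_E$. Then \eqref{eq:div} gives $V_{\chi_\cX}(\eps)=\vol(\cL+\eps\cK_\cX)$. The Weil divisor $\cK_\cX$ is the pushforward of a difference of nef $\bQ$-Cartier divisors on a higher model, so Siu's inequality gives the lower bound. The upper bound follows from the Khovanskii--Teissier inequality for $\cL$ and the moving parts of multiples of $\cL+\eps\cK_\cX$.
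\end{proof}

\section{Symmetrization of test configurations}\label{sec:sym}

In this section $(\cX,\cL)$ is a test configuration over $\ok$, twisted as in Lemma \ref{lem:vol}.

\subsection{An invariant norm}\label{sec:inv}
The \emph{midpoint} of two norms $\chi,\chi'$ is obtained by averaging the weights in a common orthogonal basis; compare the geodesics of \cite{BLXZ23}. It is the smallest norm which is at least $(\chi+\chi')/2$. So it is independent of the basis, and it is continuous for the supremum distance. An inequality such as multiplicativity, \eqref{eq:W} or \eqref{eq:C} need only be checked on orthogonal bases. Therefore it passes to midpoints.

Fix a countable family $(V_i)$ of $G$-stable subspaces of the spaces $R_N$, including all the $R_N$ themselves. Other members will be needed only in Section \ref{sec:poly}. Restricting $\chi_\cX$ gives a norm on each $V_i\otimes\ok$. Take the translates of this system under $G(\ok)\rtimes\Gal(\ok/k)$, which again come from test configurations. Take all their iterated midpoints, formed separately on each $V_i$. Let $\mathcal C$ be the closure of the resulting set under uniform convergence on each $V_i$. It is stable under midpoints.

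Every $\chi\in\mathcal C$ has the following properties, since they pass to midpoints and limits.
\begin{itemize}
\item[(a)] It is multiplicative and satisfies \eqref{eq:W} and \eqref{eq:C}, for all such maps between members of the family. Inclusions between members do not decrease $\chi$.
\item[(b)] On each $V_i$, the weights of $\chi$ have the same sum as those of $\chi_\cX$, and lie between their minimum and maximum. Moreover $\|\chi\|_\nu\leq\|\cX\|_\nu$.
\end{itemize}

\begin{lemma}
Some $\chi\in\mathcal C$ is defined over $k$ and $G$-invariant.
\end{lemma}
\begin{proof}
We argue as in \cite{Kem78}. Let $Q_i$ be the sum of the squares of the weights on $V_i$. Choose $c_i>0$ so that $Q=\sum c_iQ_i$ converges uniformly on $\mathcal C$. For the midpoint $\chi''$ of $\chi,\chi'$ and a common orthogonal basis $(s_j)$ of $V_i$, we have
\[
Q_i(\chi'')=\tfrac12Q_i(\chi)+\tfrac12Q_i(\chi')-\tfrac14\textstyle\sum_j(\chi(s_j)-\chi'(s_j))^2.
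\]
So a minimizing sequence for $Q$ is uniformly Cauchy on each $V_i$, and $Q$ has a unique minimizer in $\mathcal C$. The minimizer is fixed by $G(\ok)$ and by $\Gal(\ok/k)$. This suffices, as $G$ is smooth and $k$ is perfect.
\end{proof}

We call such a $\chi$ a \emph{symmetrization} of $\cX$. The rest of this section proves the following.

\begin{theorem}\label{thm:sym}
Let $\chi$ be a symmetrization of $\cX$. There are $G$-equivariant test configurations $\cY_j$ over $k$, positive integers $e_j$ and a constant $C$, such that $0\leq\chi_{\cY_j}/e_j\leq Cm$ on $R_m\setminus\{0\}$ and
\[
d_1(\chi_{\cY_j}/e_j,\chi)\to0,\qquad\limsup_j\Mab(\cY_j)/e_j\leq\Mab(\cX).
\]
\end{theorem}

\subsection{From the norm to finitely many valuations}
For a set $\Sigma$ of graded valuations, write $\chi_\Sigma=\inf_{v\in\Sigma}v$. Let $k'/k$ be a finite Galois extension over which every geometric component of $G$ has a rational point. In this subsection and the next we work over $k'$.

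\begin{proposition}\label{prop:finite}
There is a constant $C$ with the following property. For every $\eta>0$ there is a finite set $\Sigma$ of admissible graded valuations such that:
\begin{enumerate}
\item each $v\in\Sigma$ is at least $\chi$ on all $R_N$, and restricts to a norm on $A$;
\item $\chi_\Sigma\leq Cm$ on $R_m\setminus\{0\}$, and $V(\chi_\Sigma)\leq V(\chi)+\eta$;
\item $\chi_\Sigma$ is invariant under $G$ and $\Gal(k'/k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: homogenization.} Put $\hat\chi(s)=\lim_j\chi(s^j)/j$. This is a multiplicative family of norms, and $\hat\chi\geq\chi$. We claim that
\begin{equation}\label{eq:J}
\hat\chi(\Jac(s_0,\dots,s_n))\geq\sum_i\hat\chi(s_i)\qquad(s_i\in R_N).
\end{equation}
As in Seidenberg's theorem on integral closures \cite{Sei66}, the point is to use derivatives of all orders. Given $\delta>0$, choose $C_\delta$ with $\chi(s_i^j)\geq j(\hat\chi(s_i)-\delta)-C_\delta$ for all $i,j$. By \eqref{eq:jac} and \eqref{eq:W},
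\[
h'\hat\chi(\Jac(s_0,\dots,s_n))\geq\sum_{|\beta|=l}\chi(s^\beta)\geq h'\sum_i(\hat\chi(s_i)-\delta)-(n+1)hC_\delta.
\]
Since $h/h'\to0$ as $l\to\infty$, the claim follows.

We also have $V(\hat\chi)=V(\chi)$. Indeed, let $P_m=\{(s_i,\lambda_i)\}$ and $\cA_m$ belong to $\hat\chi$, and let $F$ be a fiber over $\bP^1$. For large $j$ we have $\chi(s_i^j)\geq j(\lambda_i-1)$. So $W_{jm}(\chi)$ contains a system with moving part $j(\cA_m-F)$. Hence $\cA_m^{n+1}-(n+1)m^nL^n\leq m^{n+1}V(\chi)$, and we let $m\to\infty$.

\emph{Step 2: localization.} We adapt the proof of \cite[Theorem 1.2.1]{Ber90}. Consider the multiplicative families $\psi\geq\hat\chi$ of seminorms (the value $\infty$ is allowed) which satisfy $\psi(1)=0$, $\psi(s^j)=j\psi(s)$ and \eqref{eq:J}. If $g$ is homogeneous and $\psi(g)<\infty$, put
\[
\psi_g(f)=\lim_j\big(\psi(g^jf)-j\psi(g)\big)\geq\psi(f).
\]
This is another such family; it satisfies \eqref{eq:J} by the first identity in \eqref{eq:jac}. We have $\psi_g(gf)=\psi(g)+\psi_g(f)$ for all $f$. A relation of this form for a fixed element is preserved by further localizations and by increasing limits.

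Given $0\neq s\in R_m$, start from $\hat\chi_s$. By Zorn's lemma there is a maximal family $v$ with $v(sf)=\hat\chi(s)+v(f)$ for all $f$. Maximality gives $v_g=v$ whenever $v(g)<\infty$, so $v$ is additive on products. Let $\Gamma$ be the set of all our families which are additive on products. We have shown that $\hat\chi=\min_{v\in\Gamma}v$ on $A$.

\emph{Step 3: linear growth.} Choose $0\neq c\in R_r$ divisible by $z_0\cdots z_n\Jac(z)$, and put $\Gamma_j=\{v\in\Gamma:v(c)\leq j\}$. On $\Gamma_j$ the values $v(z_i)$ are finite, and $v(\Jac(z))$ is at most a constant $B_j\geq0$.

Let $f$ be a form of degree $d\geq1$ in $z$, and let $i\neq0$. In the tuple $(z_0^{d-1}z_l)_l$, replace the $i$-th entry by $f$. The Jacobian of the new tuple is $z_0^{n(d-1)}(\partial f/\partial z_i)\Jac(z)$. So \eqref{eq:J} gives
\[
v(f)\leq v(\partial f/\partial z_i)+B_j\qquad(v\in\Gamma_j).
\]
By symmetry this also holds for $i=0$. If all partial derivatives vanish, then $f$ is a $p$-th power. By induction on $d$, we get $v(f)\leq B_jd$ for $f\neq0$.

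By Lemma \ref{lem:poly}, $v\leq C_1B_jm$ on $R_m\setminus\{0\}$. Hence each $v\in\Gamma_j$ is finite on all nonzero homogeneous elements, and extends to a graded valuation. It is admissible by \eqref{eq:J}, because $\dlog x=\Jac(s_0,\dots,s_n)/(s_0\cdots s_n)$ when $x_i=s_i/s_0$.

Fix $v_1\in\bigcup_j\Gamma_j$, and choose $C$ with $v_1\leq Cm$ on $R_m\setminus\{0\}$. Take $j$ large, $0\neq s\in R_m$ and $l=\lceil Cm/j\rceil$. For $v\in\Gamma_j$ we have $v(c^ls)\geq v(s)$. For the other $v\in\Gamma$ we have $v(c^ls)\geq Cm$. Thus $\hat\chi(c^ls)\geq\chi_{\Gamma_j}(s)$, and so
\[
V(\chi_{\Gamma_j})\leq(1+rC/j)^{n+1}V(\chi).
\]
Fix $j$ such that the right side is less than $V(\chi)+\eta$.

\emph{Step 4: a finite subset.} Fix $\delta>0$ and start with $\Sigma=\{v_1\}$. Suppose that $v(s)<\chi_\Sigma(s)-\delta d$ for some $v\in\Gamma_j$ and $s\in R_d$. For large $l$ put $l'=\lfloor\delta ld/(2C_1B_j)\rfloor$. On the nonzero elements of $s^lR_{l'}$ we have
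\[
\chi_\Sigma\geq l\chi_\Sigma(s),\qquad v\leq l\chi_\Sigma(s)-\delta ld/2.
\]
So adding $v$ to $\Sigma$ lowers $\dim W_{ld+l'}$ by at least $(\delta ld/2-1)\dim R_{l'}$. It therefore lowers $V(\chi_\Sigma)$ by a positive amount independent of $\Sigma$, $v$ and $s$. After finitely many additions, $\chi_\Sigma\leq\chi_{\Gamma_j}+\delta m$ on every $R_m$. For small $\delta$ this gives (1) and (2).

\emph{Step 5: invariance.} Write the coaction of $G^0$ on $s\in R_N$ as $\sum s_i\otimes f_i$, with linearly independent $f_i\in k'[G^0]$. For $v\in\Sigma$ put $v^0(s)=\min_iv(s_i)$. This is a graded valuation, because $G^0$ is geometrically integral. It satisfies \eqref{eq:J}, because $\Jac$ is multilinear and equivariant.

The subspace $\{v^0\geq\lambda\}$ is the largest $G^0$-submodule of $\{v\geq\lambda\}$. Hence $v^0$ is $G^0$-invariant and $\chi\leq v^0\leq v$. The orbit of $v^0$ under $G(k')\rtimes\Gal(k'/k)$ is finite, and we replace $\Sigma$ by the union of these orbits.
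\end{proof}

\subsection{From valuations to test configurations}
Let $\Sigma$ be any finite set of admissible graded valuations which restrict to positive norms on $A$. Write $\psi=\chi_\Sigma$ and $V=V(\psi)$. Let $(\cY_m,\cL_m)$ be the approximants of $\psi$, and put $\mu_m=\mu_{\cY_m}$.

The section ring of $\cA_m$ is integral over the algebra generated by $W_m(\psi)$. The Gauss extension of each $v\in\Sigma$ is nonnegative on that algebra. Hence
\begin{equation}\label{eq:below}
\chi_{\cY_m}\leq\psi\ \text{ on }A,\qquad\cL_m^{n+1}\to V.
\end{equation}
In the other direction, for any fixed $s\in R_j$ with $j\geq1$ we have
\begin{equation}\label{eq:fixed}
w(s)\geq\psi(s)-1\qquad\text{for all large $m$ and all }w\in\operatorname{Supp}\mu_m.
\end{equation}
To see this, let $u\in R_1$ generate $L$ at the center of $w$. By \eqref{eq:mono}, $mw(u)\leq w(s_0)\leq\psi(s_0)$, so $w(u)$ is bounded above independently of $m$ and $w$. Write $m=lj+j'$ with $0\leq j'<j$. Then $w(s^lu^{j'})\geq l\psi(s)-1$, and we divide by $l$.

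The next lemma is a variant of the orthogonality estimate of \cite{BDPP13}.

\begin{lemma}\label{lem:orth}
Let $U$ be a finite set of pairs $(c,\lambda)$, where $\lambda\in\bZ_{\geq0}$ and the sections $c\in R_r$ have no common zero divisor. Put $g_U(w)=\min_U(w(c)-\lambda)$. If $g_U\leq\gamma$ on $\Sigma$ for an integer $\gamma\geq0$, then $\limsup_m\int g_U\,d\mu_m\leq\gamma$.
\end{lemma}
\begin{proof}
Adding $\gamma$ to each $\lambda$, we may assume $\gamma=0$. Put $\cU=\Mov(U)$. Let $\delta>0$ be small and rational, let $j$ be sufficiently divisible, and put $i=\delta j$.

Let $\sigma$ be a section of $j\cL_m-i\,\cU$. By \eqref{eq:below}, both $\sigma c^i$ and $\sigma(t^{-\lambda}c)^i$ lie in $W_j(\psi)$ for all $(c,\lambda)\in U$. The first condition and the normality of $X$ give $\sigma=\sum_{l\geq0}t^{-l}\sigma_l$ with $\sigma_l\in R_{j-ir}$. The second gives $v(\sigma_l)\geq l-ig_U(v)\geq l$ for $v\in\Sigma$. So $\sigma\in W_{j-ir}(\psi)$. By Siu's inequality,
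\[
\cL_m^{n+1}-(n+1)\delta\,\cL_m^n\cdot\cU\leq\vol(\cL_m-\delta\,\cU)\leq(1-\delta r)^{n+1}V.
\]
Letting $m\to\infty$ and then $\delta\to0$, we get $\liminf\cL_m^n\cdot\cU\geq rV$. Now apply \eqref{eq:mov}.
\end{proof}

\begin{proposition}\label{prop:key}
There is a constant $C_0$, depending only on $n$ and $p$, with the following property. Let $a,b>0$, and let $P$ be a finite set of pairs $(\tau,\lambda_\tau)$ with $0\neq\tau\in R_{-a,b}$, $\lambda_\tau\in\bZ_{\geq0}$ and $v(\tau)\geq\lambda_\tau$ for all $v\in\Sigma$. Then for infinitely many $m$,
\[
a\,\cL_m^n\cdot\cK_{\cY_m}\leq b\,\cL_m^{n+1}-\cL_m^n\cdot\Mov(P)+C_0aL^n.
\]
\end{proposition}

The constant $C_0$ does not change when $\Sigma$ is rescaled. This will make the error term harmless.

\begin{proof}
By \eqref{eq:mov}, it suffices to show that $\int\max_P(\lambda_\tau-w(\tau))\,d\mu_m\leq C_0a$. Remove elements of $\Sigma$ for as long as $\psi|_A$ does not change. Then each $v_0\in\Sigma$ has a \emph{peak section}, that is, a homogeneous $s\in A$ with $v_0(s)<v(s)$ for all other $v\in\Sigma$.

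\emph{Step 1: charts.} A \emph{chart} consists of coordinates $x$, a vector $\rho\in\bR^n$, and nonzero sections $u\in R_1$ and $c\in R_r$, such that:
\begin{itemize}
\item $cx_i^{\pm1}\in R_r$ for all $i$, and $c\tau(\dlog x)^a\in R_{r+b}$ for all $\tau$;
\item if $p=0$, then $cu^m\theta_i(s/u^m)\in R_{m+r}$ for all $i$, $m$ and $s\in R_m$;
\item if $p>0$, then $cs_J\in R_{m+r}$ for all $q$, $J$, $m$ and $s\in R_{qm}$.
\end{itemize}
Its \emph{weight} is
\[
\lambda=\Big\lfloor\min_{v\in\Sigma}\Big(v(c)-n\eps_v(x)-\sum_i|v(x_i)-\rho_i|\Big)\Big\rfloor.
\]

Call a prime divisor $Z\subset X$ \emph{good} for $(x,u)$ if $u$, the $x_i$ and $\dlog x$ have order zero along $Z$. For good $Z$, the $\theta_i$ preserve $\cO_{X,Z}$, and the $x^J$ form a basis of $\cO_{X,Z}$ over its subring of $q$-th powers. So the conditions above are automatic along $Z$.

Only finitely many $Z$ are not good. For these, $\eps_{\ord_Z}(x)$ is finite, since $\ord_Z\dlog y\geq-1$ for all $y$. By \eqref{eq:theta} and Lemma \ref{lem:frob}, the conditions hold once $c$ vanishes to sufficiently high order along these $Z$. Note also that every $Z$ is good for some $(x,u)$, because $k'$ is perfect and $X$ is normal.

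For each $v_0\in\Sigma$ take a chart with $\eps_{v_0}(x)\leq1$ and $\rho_i=v_0(x_i)$. Multiplying $c$ by a power of a peak section, we arrange that $c$ is a peak section for $v_0$. Add finitely many further charts so that the sections $c$ have no common zero divisor. Finally, replace the sections $c$ by high powers of a common degree $r$. All weights are then nonnegative, and the chart attached to $v_0$ has $v_0(c)-\lambda\leq n+1$.

Let $U$ be the set of the pairs $(c,\lambda)$. Lemma \ref{lem:orth} gives
\begin{equation}\label{eq:g}
\limsup_m\int g_U\,d\mu_m\leq n+1.
\end{equation}

\emph{Step 2: comparing the degrees $m$ and $m+r$.} Put $\ell_m(w)=\max_{(s,\lambda')\in P_{m+r}}(\lambda'-w(s))$. Then
\begin{equation}\label{eq:ell}
w(s)\geq\psi(s)-1-\ell_m(w)\qquad(s\in R_{m+r}).
\end{equation}
Put $a_m=\cA_m^{n+1}$ and $\cU=\Mov(U)$. Since $\lambda\leq\psi(c)$ in every chart, $D=\cA_{m+r}-\cA_m-\cU$ is linearly equivalent to an effective divisor. The divisors $\cA_{m+r}$, $\cA_m$ and $\cU$ are nef, so
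\[
a_{m+r}\geq(\cA_m+\cU)^{n+1}+\cA_m^n\cdot D\geq a_m+(n+1)\cA_m^n\cdot\cU+\cA_m^n\cdot D.
\]
This says that $\cA_m^n\cdot\cA_{m+r}\leq a_{m+r}-n\cA_m^n\cdot\cU$.

As $a_m\sim Vm^{n+1}$, there is a sequence of $m$ along which $a_{m+r}-a_m\leq((n+1)rV+o(1))m^n$. Along it, the equality case of \eqref{eq:mov} gives
\begin{equation}\label{eq:ellint}
\begin{aligned}
L^n\!\int\ell_m\,d\mu_m&=\cL_m^n\cdot\cA_{m+r}-(m+r)\cL_m^{n+1}\\
&\leq n(r\cL_m^{n+1}-\cL_m^n\cdot\cU)+o(1)=nL^n\!\int g_U\,d\mu_m+o(1).
\end{aligned}
\end{equation}

\emph{Step 3: a pointwise bound.} Fix a large $m$, a valuation $w=w_E\in\operatorname{Supp}\mu_m$, and a chart. Put
\[
g=w(c)-\lambda,\qquad\ell=\ell_m(w),\qquad\kappa=\ell+(n+1)(g+1).
\]
Apply \eqref{eq:fixed} to $cx_i^{\pm1}$ and to $c\tau(\dlog x)^a$. Since the valuations in $\Sigma$ are admissible, we get
\begin{equation}\label{eq:near}
|w(x_i)-\rho_i|\leq g+1,\qquad\lambda_\tau-w(\tau)\leq g+1+a\,w(\dlog x).
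\end{equation}
We claim that
\begin{equation}\label{eq:claim}
w(\dlog x)\leq n\max\{p,1\}\,\kappa.
\end{equation}
Granting this, we choose for each $w$ the chart with $g=g_U(w)$, and integrate. The proposition then follows from \eqref{eq:g} and \eqref{eq:ellint}.

To prove the claim, take $s_0,\dots,s_n\in R_m$ as in \eqref{eq:mono}, and put $y_j=s_j/s_0$.

\emph{Case $p=0$.} Put $f_j=s_j/u^m$. By \eqref{eq:theta},
\[
\psi(cu^m\theta_if_j)\geq\psi(s_j)+\lambda\geq w(s_j)+\lambda.
\]
By \eqref{eq:ell}, $w(\theta_if_j/f_j)\geq-(g+1+\ell)\geq-\kappa$. Hence $w(\theta_iy_j/y_j)\geq-\kappa$. The residues of the functions $t^{-w(y_j)}y_j$ form a separating transcendence basis of the function field of $E$, so $w(\dlog y)=0$. Since $\dlog y=\det(\theta_iy_j/y_j)\dlog x$, the claim follows.

\emph{Case $p>0$.} Now the residues need not be separating, and we use derivatives of all orders. For $s\in R_{qm}$, Lemma \ref{lem:frob} gives
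\[
\psi(cs_J)\geq\psi(s)/q+\lambda-\langle J,\rho\rangle/q.
\]
By \eqref{eq:ell} and \eqref{eq:near} we obtain
\begin{equation}\label{eq:comp}
w(x^Js_J^q)\geq\psi(s)-q\kappa.
\end{equation}
Taking $s=s_0^q$ shows that $\kappa\geq0$.

Let $B=\bigcup_lR_{lm}/s_0^l$ be the coordinate ring of $\{s_0\neq0\}$, and let $f=\sigma/s_0^l\in B$ with $l\geq1$. For $|\alpha|\geq l$ choose $q$ with $|\alpha|<q\leq p|\alpha|$. Applying \eqref{eq:comp} to $\sigma s_0^{q-l}$ gives
\[
w(\Theta_\alpha f)\geq\psi(\sigma)-lw(s_0)-p\kappa|\alpha|.
\]
So for any $\kappa'>p\kappa$, the Gauss valuation on convergent power series defines a valuation
\[
w'(f)=\min_\alpha\big(w(\Theta_\alpha f)+\kappa'|\alpha|\big)\leq w(f)
\]
on $B$. The case $l=1$ shows that $w'(y_j)=w(y_j)$. Since $w$ is monomial on $k'[y]$, it follows that $w'=w$ on $k'[y]$.

The extension $K/k'(y)$ is algebraic, so every element of $K$ is a quotient of an element of $B$ by an element of $k'[y]$. Thus $w'\leq w$ on $K$, which forces $w'=w$. Consequently $w(\theta_if)\geq w(f)-\kappa'$ on $B$, and hence on $K$. Apply this to coordinates $y'$ with $w(\dlog y')=0$, which exist by Lemma \ref{lem:comp}. We get $w(\dlog x)\leq n\kappa'$, and the claim follows.
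\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
By (b), $V_\chi(\eps)=V_{\chi_\cX}(\eps)$, and in particular $V(\chi)=V_0:=\cL^{n+1}$. Let $\eps=a/b>0$ be small. Let $P$ consist of the pairs $(\tau,\lfloor\chi(\tau)\rfloor)$, where $\tau$ runs through an orthogonal basis of $R_{-a,b}$. These weights are nonnegative by (b) and Lemma \ref{lem:vol}. Take $\Sigma$ from Proposition \ref{prop:finite}.

For an integer $d\geq1$, apply Proposition \ref{prop:key} to $d\Sigma$ and to $P$ with its weights multiplied by $d$. This multiplies $\Mov(P)^{n+1}$ by $d$. The approximants $\cY_m$ of $d\chi_\Sigma$ descend to $k$ and are $G$-equivariant. By \eqref{eq:below}, $\chi_{\cY_m}/d\leq\chi_\Sigma$ and $d_1(\chi_{\cY_m}/d,\chi_\Sigma)\to0$. By the Khovanskii--Teissier inequality,
\[
\liminf_m\frac{\cL_m^n\cdot\cK_{\cY_m}}d\leq\frac1\eps\Big(V(\chi_\Sigma)-V(\chi_\Sigma)^{\frac n{n+1}}\Big(\frac{\Mov(P)^{n+1}}{b^{n+1}}\Big)^{\frac1{n+1}}\Big)+\frac{C_0L^n}d.
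\]
Let $d\to\infty$, then $\eta\to0$, and then $b\to\infty$ with $\eps$ fixed. By Fujita approximation, the right side tends to
\[
\eps^{-1}\big(V_0-V_0^{n/(n+1)}V_\chi(-\eps)^{1/(n+1)}\big).
\]
By Lemma \ref{lem:vol}, this tends to $\cL^n\cdot\cK_\cX$ as $\eps\to0$. In the same limits $\cL_m^{n+1}/d\to V_0$ and $d_1(\chi_\Sigma,\chi)\to0$. A diagonal sequence has the required properties.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{K-semistability}
\begin{proof}[Proof of Theorems \ref{thm:quant} and \ref{thm:main}(1)]
By Lemma \ref{lem:comp}(2), the hypothesis of Theorem \ref{thm:quant} gives $\Mab(\cY)\geq-c\|\cY\|_\nu$ for all $G$-equivariant $\cY$. Let $\cX$ be a test configuration over $\ok$, and take $\chi$, $\cY_j$ and $e_j$ from Theorem \ref{thm:sym}. Convergence in $d_1$ and the uniform bound give $\|\cY_j\|_\nu/e_j\to\|\chi\|_\nu\leq\|\cX\|_\nu$. Hence
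\[
\Fut(\cX)\geq\Mab(\cX)\geq\limsup_j\Mab(\cY_j)/e_j\geq-c\|\cX\|_\nu.
\]
The case $c=0$ is Theorem \ref{thm:main}(1).
\end{proof}

\subsection{K-polystability}\label{sec:poly}
We now work over $\ok$. The hypothesis will give $d_1(\chi,\chi_\xi)=0$ for a symmetrization $\chi$. We must turn this asymptotic equality into an exact one.

Let $\omega_A=\bigoplus_mH^0(X,K_X+mL)$ be the canonical module of $A$. We define a submodule $\Lambda\subset\omega_A$. If $p>0$, it is the test module $\tau(\omega_A)$, the smallest nonzero submodule stable under $\Tr$. If $p=0$, it is the multiplier module, the pushforward of the canonical sheaf of a resolution of $\Spec A$. In both cases $\Lambda$ is graded, defined over $k$, invariant under automorphisms, and equal to $\omega_A$ on the smooth locus.

We use the following standard facts, for a fixed $0\neq f\in A$. If $p>0$, then $\Tr^e(f^j\Lambda)=\tau(\omega_A,f^{j/q})$, and $\tau(\omega_A,f^\gamma)=\Lambda$ for small $\gamma>0$; see \cite[\S4]{ST14}. So for some $0<\gamma<1$,
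\begin{equation}\label{eq:test}
\Tr^e(f^j\Lambda)=\Lambda\qquad\text{whenever }j\leq\gamma q.
\end{equation}
If $p=0$, the multiplier module of $f^\gamma$ equals $\Lambda$ for small $\gamma$. Multiplier modules reduce to test modules at general closed points of a model over a finitely generated ring; see \cite[\S6]{HY03} and \cite{ST08}. So \eqref{eq:test} holds on all general reductions, with one and the same $\gamma$.

\begin{lemma}\label{lem:F}
If $p>0$, there is $\eps_0>0$ such that $\Tr^e(c\,\omega_A)\supset\Lambda$ for all nonzero $c\in R_j$ with $j\leq\eps_0q$. If $p=0$, a single $\eps_0$ has this property on all general reductions.
\end{lemma}
\begin{proof}
Let $\partial^{[\alpha]}$ be the Hasse derivatives of $\operatorname{Frac}A$ with respect to $z_0,\dots,z_n$. By Eisenstein's theorem on algebraic power series, applied to generators of $A$, there is $0\neq f\in A$ with $f^{|\alpha|}\partial^{[\alpha]}A\subset A$ for all $\alpha$. This is the implicit function theorem for finitely many fixed equations, so the same $f$ works on general reductions. Put $\eps_0=\gamma/C_1$.

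By Lemma \ref{lem:poly}, some multiple $cc'$ is a nonzero form in $z$ of degree $d\leq\gamma q<q$. We may assume that a monomial $z^\alpha$ occurs in it with coefficient $1$. For $\sigma\in\omega_A$, the map
\[
s\mapsto\Tr^e\big(\sigma f^d\partial^{[\alpha]}(c's)\big)
\]
lies in $\operatorname{Hom}_A(F^e_*A,\omega_A)$. By duality it equals $s\mapsto\Tr^e(\sigma's)$ for some $\sigma'\in\omega_A$. Taking $s=c$ gives $\Tr^e(f^d\omega_A)\subset\Tr^e(c\,\omega_A)$. Now apply \eqref{eq:test}.
\end{proof}

We include the spaces $\Lambda_m\subset R_{1,m}$ in the family $(V_i)$ of Section \ref{sec:inv}. Note that the symmetrized norm on $\Lambda_m$ may be smaller than the restriction of the one on $R_{1,m}$.

\begin{proposition}\label{prop:lower}
Let $\chi$ be a symmetrization with $d_1(\chi,\chi_\xi)=0$. Then $\chi\geq\chi_\xi$ on $\Lambda_m$ for all $m\geq1$.
\end{proposition}
\begin{proof}
Fix $\delta>0$, and choose $\delta_0>0$ with $\delta_0m^n<(1-\delta_0)(\eps_0/2)^n$. Call $s\in R_j$ \emph{$\delta$-good} if $\chi(s)\geq\chi_\xi(s)-\delta j$. The initial forms of $\delta$-good elements span a graded subalgebra $B'\subset A$. Using common orthogonal bases, we see that $B'_j$ has codimension $o(j^n)$ in $R_j$.

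For every $f\in K^*$, a dimension count gives $B'_j\cap fB'_j\neq0$ for large $j$. So $B'_j$ is birational for large $j$. By Fujita approximation, there are $\delta$-good $s_1,\dots,s_l\in R_r$ whose initial forms generate an algebra $B$ with $\dim B_j\geq(1-\delta_0)\dim R_j$ for all large multiples $j$ of $r$.

Let $\chi'$ be an iterated midpoint of finitely many translates of $\chi_\cX$, so close to $\chi$ that the $s_i$ are $2\delta$-good for $\chi'$. It suffices to prove
\begin{equation}\label{eq:lower}
\chi'\geq\chi_\xi-2\delta m\quad\text{on }\Lambda_m.
\end{equation}
If $p=0$, spread out these test configurations, the torus action, the algebra $B$, and the finitely many orthogonal bases of $R_r$ and $\Lambda_m$ that are involved. At a general closed point, form the same iterated midpoint from the reduced test configurations. On $R_r$ and $\Lambda_m$ it is the reduction of $\chi'$, and the Hilbert functions of $A$ and $B$ are unchanged. Since \eqref{eq:lower} can be read off a common orthogonal basis, we may assume $p>0$.

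Fix nonzero $T$-eigenvectors $u\in R_1$ and $\sigma\in\Lambda_{m_0}$, and a homogeneous $c_1\neq0$ with $c_1\omega_A\subset\sigma A$. For $0<i<r$ put $B_{jr+i}=u^iB_{jr}$. Take $q$ large, $j=\lfloor\eps_0q/2\rfloor$ and $j'=qm-m_0-j$.

We claim that $\Tr^e(\sigma B_jB_{j'})$ spans $\Lambda_m$. Otherwise some nonzero linear form $\phi$ on $\Lambda_m$ kills it. Consider the bilinear pairing
\[
R_j\times R_{j'}\to\ok,\qquad(c,c')\mapsto\phi(\Tr^e(\sigma cc'))^q.
\]
Its left kernel is zero, by Lemma \ref{lem:F} applied to $c_1c$. It vanishes on $B_j\times B_{j'}$. So $\dim B_j\leq\dim R_{j'}/B_{j'}$, which for large $q$ contradicts the choice of $\delta_0$.

The operator $\Tr^e$ divides $\xi$-weights by $q$. By the claim, $\Lambda_m$ therefore has a $\chi_\xi$-orthogonal basis of elements $y=\Tr^e(\sigma u^is)$, where $i<2r$, $s$ is a product of the $s_1,\dots,s_l$, and $\chi_\xi(y)=\chi_\xi(\sigma u^is)/q$. By multiplicativity and \eqref{eq:C},
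\[
\chi'(y)\geq\chi_\xi(y)-2\delta m-O(1/q).
\]
Letting $q\to\infty$ proves \eqref{eq:lower}.
\end{proof}

Norms on spaces $V_1,\dots,V_l$ are split by a real cocharacter of $H=\prod\GL(V_i)$. They therefore induce a norm on every $H$-module. This construction commutes with midpoints and limits, since any two systems of norms are split by a common torus.

\begin{lemma}\label{lem:kempf}
Let $V_1,\dots,V_l$ be members of the family on which $\chi_\cX$ has integer weights and $\chi=\chi_\xi$. Let $y$ be a $k$-point of an $H$-module defined over $k$. Assume that $G$ and $T$ fix $y$, and that $\chi_\cX(y)\geq0$. Then the norms $\chi_\cX|_{V_i}$ are split by a one-parameter subgroup of $H$ which fixes $y$.
\end{lemma}
\begin{proof}
Let $\lambda$ split $\chi_\cX$, and let $y_0=\lim_{t\to0}\lambda(t)y$. Suppose that $y_0\notin Hy$. By \cite[Lemma 1.1]{Kem78}, there is an equivariant polynomial map $\Phi$ to an $H$-module, defined over $k$, whose zero set is $\overline{Hy}\setminus Hy$. Then $\Phi(y)\neq0$ and $\chi_\cX(\Phi(y))\geq1$. This inequality passes to translates, midpoints and limits, so $\chi_\xi(\Phi(y))\geq1$. That is impossible, since $T$ fixes $\Phi(y)$.

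So $y_0\in Hy$. By \cite[Theorem 3.3]{BMRT13}, it follows that $y_0=uy$ for some $u$ in the unipotent radical of the parabolic subgroup of $\lambda$. Then $u^{-1}\lambda u$ fixes $y$ and splits the same norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By part (1), the pair is K-semistable over $\ok$. Let $\Fut(\cX)=0$. Then $\Mab(\cX)=0$ and $\cX_0$ is reduced. After replacing $L$ by a multiple and twisting, $\cL$ is an ample line bundle, and $\chi_\cX$ is positive on $A$ and has integer values.

\emph{Step 1: an auxiliary algebra.} Let $E$ be a component of $\cX_0$. As in \eqref{eq:mono}, for some $d$ there are $n+1$ algebraically independent elements of $R_d$ on which $w_E=\chi_\cX$, and in which $w_E$ is monomial. Since $\cL$ is ample, $w_E$ has a peak section among the valuations of $\cX$. So every $\Lambda_j$ with $j$ large contains a nonzero element on which $w_E=\chi_\cX$. Multiplying, we find for all large $m$ elements $s_0,\dots,s_n\in\Lambda_m$ such that
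\begin{equation}\label{eq:mono2}
w_E(s_i)=\chi_\cX(s_i),\qquad w_E\text{ is monomial on the polynomial ring }\ok[s_0,\dots,s_n].
\end{equation}
Fix $m$ so large that this holds for every $E$, that $\Lambda_{m-1}\neq0$, and that the sections in $\Lambda_m$ of $K_X+mL$ have no common zero divisor.

Let $S\subset\bigoplus R_N$ be the bigraded algebra generated by $\Lambda_m$ and $\Lambda_{m+1}$. Its homogeneous fractions give all the $\bK_N$. Add its graded pieces to the family $(V_i)$, and let $\chi$ be a symmetrization of $\cX$. Theorem \ref{thm:sym} and the hypothesis give $T$ and $\xi$ with $d_1(\chi,\chi_\xi)=0$.

\emph{Step 2: $\chi=\chi_\xi$ on $S$.} First, $\chi\leq\chi_\xi$ on $A$. Indeed, suppose that $\chi(s)>\chi_\xi(s)$. For small $\delta>0$, the difference $\chi-\chi_\xi$ is then at least a fixed positive multiple of $l$ on $s^lR_{\lfloor\delta l\rfloor}$. This contradicts $d_1(\chi,\chi_\xi)=0$.

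Lemma \ref{lem:vol} can be written as
\[
V_{\chi_\cX}(\eps)=(1-\bar S\eps)V_{\chi_\cX}(0)+(n+1)L^n\Mab(\cX)\eps+O(\eps^2).
\]
Apply this also to the product test configurations $\cX_{\xi'}$ with $\cL$ ample and positive norm. The function $V_{\chi_{\xi'}}(\eps)$ is linear in $\xi'$, and hence so is $\Mab(\cX_{\xi'})$. The latter is nonnegative and unchanged by adding scalars, so it vanishes. By linearity, $V_{\chi_\xi}(\eps)=(1-\bar S\eps)V_{\chi_\xi}(0)+O(\eps^2)$. As $V_\chi(0)=V_{\chi_\xi}(0)$, we conclude that $V_\chi(\eps)-V_{\chi_\xi}(\eps)=O(\eps^2)$.

Now let $0\neq s\in R_{a,b}$ with $a,b>0$. Let $\eps>0$ be small and rational, let $j$ be large and divisible, and put $b'=ja/\eps$. Some member $s'$ of a common orthogonal basis of $R_{-ja,b'}$ has $\chi(s')-\chi_\xi(s')\geq-O(\eps^2)b'$. Since $s^js'\in A$, we get
\[
0\geq j(\chi(s)-\chi_\xi(s))-O(\eps)ja.
\]
So $\chi\leq\chi_\xi$ on $R_{a,b}$, and hence on the pieces of $S$ by (a). The reverse inequality on $S$ follows from Proposition \ref{prop:lower} and multiplicativity.

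\emph{Step 3: $\cX$ comes from an action on $(X,L)$.} Let $V_1,\dots,V_l$ be the pieces of $S$ up to a degree which contains a presentation of $S$, and let $y_1$ be their multiplication table. The reduced stabilizer $H_0\subset H$ of $y_1$ is the group of graded automorphisms of $S$. It acts on the $\bK_N$ and preserves
\[
R_1=\{s\in\bK_{0,1}:s\Lambda_m\subset\Lambda_{m+1}\}.
\]
So $H_0$ acts on $(X,L)$. Multiplicativity means that $\chi_\cX(y_1)\geq0$. By Lemma \ref{lem:kempf}, the norms $\chi_\cX|_{V_i}$ are split by a one-parameter subgroup $\lambda$ of $H_0$.

We claim that $\cX$ is the test configuration $\cX_\lambda$ induced by any such $\lambda$. Let $\chi_\lambda$ be the graded valuation given by the lowest $\lambda$-weight. For each $E$ we have $\chi_\lambda\leq w_E$ on $\Lambda_m$ and $\Lambda_{m+1}$, and hence on $S$. By \eqref{eq:mono2}, equality holds on $\ok[s_0,\dots,s_n]$. Every element of $K$ is a quotient of an element of $S$ by an element of this ring. So $\chi_\lambda\leq w_E$ on $K$, which forces equality on $K$. Thus $\cX_0$ has only one component $E$, and $w_E=\chi_\lambda$ on $\Lambda_m$ and $\Lambda_{m+1}$. Hence $w_E=\chi_\lambda$ in all degrees, and the claim follows.

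\emph{Step 4: the boundary.} It remains to choose $\lambda$ so that it preserves $\Delta$. Let $\lambda'$ be any one-parameter subgroup of $H_0$, and consider $\cX_{\lambda'}$. By Riemann--Roch, $\cL^{n+1}$ and $\cL^n\cdot K_{\cX_{\lambda'}/\bP^1}$ are fixed rational combinations of the weights of $\lambda'$ on finitely many lines $\det R_j$. If $d\Delta$ is integral, then $d\,\cL^n\cdot\Delta_{\cX_{\lambda'}}$ is minus the lowest weight of $\lambda'$ in the Chow form of $d\Delta$ \cite[\S2]{Mum77}. Take $d$ divisible and twist this Chow form by a character. We obtain a nonzero vector $y_2$ in an $H_0$-module, defined over $k$, with
\[
\chi_{\lambda'}(y_2)=-dL^n\Fut(\cX_{\lambda'})\qquad\text{for all }\lambda'.
\]
The groups $G$ and $T$ act on $y_2$ by characters. By K-semistability these are trivial on all one-parameter subgroups, so they have finite order. Replacing $y_2$ by a tensor power, we may assume that $G$ and $T$ fix it.

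Since $H_0$ is the stabilizer of a vector, every finite-dimensional $H_0$-module embeds in a finite-dimensional $H$-module \cite[Theorem 2.1]{Gro97}. Taking the sum of the Galois conjugates, we get such an embedding over $k$. In it $\chi_\cX(y_2)=\chi_\lambda(y_2)=0$. Now apply Lemma \ref{lem:kempf} to $(y_1,y_2)$. It gives a one-parameter subgroup of $H_0$ which splits $\chi_\cX$ and preserves $\Delta$. By Step 3 it induces $\cX$, so $\cX$ is a product.
\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $G$ be the Galois group. The $G$-equivariant test configurations $\cX$ of $X$ correspond to the test configurations $\cY$ of $Y$, by taking quotients in one direction and normalizations in the other. Logarithmic forms pull back to logarithmic forms. So $\cK_\cX-\pi^*\cK_\cY$ is an effective divisor on the central fiber, and it is zero if the ramification is tame. Thus $\Mab(\cX)\geq\Mab(\cY)$, with equality if $\deg\pi$ is invertible. The first assertion follows from Theorem \ref{thm:main}(1), and the second from the equality.
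\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
The valuations $w_E|_K$ of an equivariant test configuration are invariant. Their centers therefore equal $X$, and they are trivial. So the test configuration is a twist of the trivial one. Its norm is a multiple of the degree, and so is any limit of such norms. Now apply Theorem \ref{thm:main}(2).
\end{proof}

Finally, we show that two hypotheses of Theorem \ref{thm:main} are needed.

\begin{example}\label{ex:sharp}
Let $X=\bP^1$ and let $G$ be finite. Allow any field $k$ and any $\bQ$-divisor $\Delta$ for which $L=-(K_X+\Delta)$ has degree $d>0$. We repeat the computation behind Tian's criterion \cite{OS12}.

Twist a test configuration so that its largest weight on $R_m$ is $0$ for divisible $m$, and let $s\in R_m$ attain it. Write $w_E|_K=c_E\ord_{P_E}$ and $\varphi_E=\min_{R_m}w_E/m$. Then
\[
\cK_\cX+\cL\sim_\bQ\sum b_E\big(c_E(1-\mult_{P_E}\Delta)+\varphi_E\big)E,\qquad\cL^2=d\int\varphi_E\,d\mu_\cX.
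\]
Hence $\Mab(\cX)=\int\big(c_E(1-\mult_{P_E}\Delta)+\varphi_E/2\big)\,d\mu_\cX$. In particular, the test configuration with valuation $\ord_P$, for a rational point $P$, has $\Mab=1-\mult_P\Delta-d/2$.

If $\cX$ is equivariant and $D$ is the $G$-average of $\dv(s)/m$, then $\varphi_E\geq-c_E\mult_{P_E}D$. So the pair is equivariantly K-semistable provided that $\mult_PD\leq2(1-\mult_P\Delta)$ for all closed points $P$ and all invariant effective $D$ of degree $d$. This condition holds in both of the following cases.
\begin{enumerate}
\item Let $k$ be imperfect and $G$ trivial. Let $P$ be the closed point $x^p=a$ with $a\notin k^p$, and let $\Delta=P/(2p)$. Here $d=3/2$. Over $\ok$ the boundary is half of a point, and this point gives $\Mab=-1/4$.
\item Let $k=\bC$, let $G$ be generated by $x\mapsto-x$ and $x\mapsto1/x$, and let $\Delta=-\frac12([0]+[\infty])$. Here $d=3$, and every orbit has at least two points. A general point gives $\Mab=-1/2$.
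\end{enumerate}
\end{example}

\end{document}
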